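\documentclass[a4paper,11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{enumerate}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\tH}{\widetilde{H}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{rmq}[thm]{Remark}

\title{Dehn functions of compactly presented simple groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We prove that there is an integer $d$ such that every finitely generated group is a discrete undistorted subgroup of a compactly presented, simple, totally disconnected locally compact group with Dehn function at most $n^d$. No hypothesis on the word problem is needed.

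We also realize, as the Dehn function of such a simple group, every function $f\geq n^{d+2}$ for which $f(n)/n$ is superadditive. In particular every real number $\alpha\geq d+2$ is the isoperimetric exponent of a compactly presented simple group.
\end{abstract}

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection*{Dehn functions of locally compact groups}

A compact presentation of a locally compact group $G$ consists of a compact generating set and a set of defining relations of bounded length. Like a finite presentation, it has a Dehn function $\delta_G$, which counts the defining relations needed to fill a loop of length $n$. We write $f\preccurlyeq g$ when $f(n)\leq Cg(Cn)+Cn+C$ for some constant $C$, and $f\approx g$ when $f \preccurlyeq g \preccurlyeq f$. The $\approx$-class of $\delta_G$ depends only on the quasi-isometry type of $G$.

For Lie groups and $p$-adic algebraic groups this invariant has been studied in depth \cite{CT}. Much less is known about general totally disconnected locally compact (t.d.l.c.) groups. Le Boudec \cite{LB} showed that Neretin's simple groups are compactly presented, and bounded their Dehn functions by those of the Higman--Thompson groups. The latter are now known to be polynomially bounded \cite{Wei}, by $n^6$ in the case of Thompson's group $V$ \cite{Lor}. Other compactly presented simple groups were constructed by Bonn and Giersbach \cite{BG}.

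These examples raise two general questions. What does a polynomial Dehn function imply about a compactly presented group? And which functions are Dehn functions? For finitely presented groups both answers are governed by computability. We show that above a fixed polynomial these constraints disappear for t.d.l.c.\ groups, even simple ones. Throughout, \emph{simple} means simple as an abstract group.

\subsection*{Subgroups}

By Higman's theorem \cite{Hig}, a finitely generated group embeds in a finitely presented group exactly when it is recursively presented. Birget, Olshanskii, Rips and Sapir \cite{BORS} proved that it embeds in a finitely presented group with polynomially bounded Dehn function exactly when its word problem is in NP. By the nondeterministic time hierarchy, no single polynomial serves for all such groups. Our first result contrasts with all three statements.

\begin{thm}\label{thma}
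There is an integer $d$ with the following property. Every finitely generated group is isomorphic to a discrete undistorted subgroup of a non-discrete, compactly presented, simple t.d.l.c.\ group $G$ with $\delta_G\preccurlyeq n^d$.
\end{thm}

Every countable group embeds in a finitely generated one, so every countable group is a discrete subgroup of such a $G$. Thus a polynomial isoperimetric inequality of degree $d$ imposes no restriction at all on countable discrete subgroups.

\subsection*{Prescribing the Dehn function}

The set of real numbers $\alpha$ such that $n^\alpha$ is the Dehn function of a finitely presented group is countable, and is dense in $[2,\infty)$ \cite{BB}. Membership is closely tied to the time needed to compute the digits of $\alpha$ \cite{SBR,Ol2}. A finitely presented simple group has solvable word problem, so its Dehn function is recursively bounded. Our second result shows that nothing of this kind holds for compact presentations. Recall that $g$ is superadditive if $g(m+n)\geq g(m)+g(n)$ for all $m,n\geq 1$.

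\begin{thm}\label{thmb}
Let $d$ be as in Theorem \ref{thma}. Let $f$ be any function such that $f(n)\geq n^{d+2}$ and $f(n)/n$ is superadditive. Then there is a non-discrete, compactly presented, simple t.d.l.c.\ group $G$ with $\delta_G\approx f$. Moreover $G$ can be chosen to contain any given finitely generated group as a discrete undistorted subgroup.
\end{thm}

The hypothesis holds whenever $f(n)/n^{d+2}$ is non-decreasing and at least $1$. There is no upper restriction on the growth of $f$.

\begin{cor}\label{corc}
For every real number $\alpha\geq d+2$ there is a compactly presented simple t.d.l.c.\ group with Dehn function $n^\alpha$. These groups are pairwise non-quasi-isometric, and all but countably many of them are not quasi-isometric to any finitely generated group.
\end{cor}

Giersbach \cite{Gie} obtained continuum many quasi-isometry classes of compactly \emph{generated} simple groups. De la Salle and Tessera \cite{ST} asked whether there are uncountably many quasi-isometry classes of large-scale simply connected vertex-transitive graphs. The Cayley--Abels graphs of the groups in Corollary \ref{corc} form such a family, and they are distinguished by their isoperimetric exponents.

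The constant $d$ is inherited from \cite{BORS}, and we make no attempt to optimize it. We do not know whether Theorem \ref{thma} holds with $d=2$, or whether every real number between $2$ and $d+2$ is an isoperimetric exponent. We also prove nothing new about the Dehn function of Neretin's group itself.

\subsection*{Strategy}

A compact group can store infinitely many bits, while its multiplication table consists of relations of length three. De la Salle and Tessera \cite{ST} exploited this by twisting a Cayley graph along the cosets of a subgroup with infinite second cohomology. Section \ref{sec-twist} is a group-theoretic form of their idea. The twist alone does not change the quasi-isometry type.

We use the twist to store the word problem of an arbitrary group $\Gamma$. For each word $w$ we get a word $c_w$, of linear length, which equals a fixed involution $z$ if $w=1$ in $\Gamma$ and is trivial otherwise. We then impose the relations $[c_w,w]=1$ for \emph{all} $w$. This family is independent of $\Gamma$ and easy to recognize, so \cite{BORS} is applied only once, to a fixed group. The outcome is that $z$ commutes with exactly the relations of $\Gamma$, and Higman's rope trick turns this into an embedding of $\Gamma$. For Theorem \ref{thmb} we amalgamate along a cyclic subgroup of prescribed distortion, as is classical for discrete groups \cite[III.$\Gamma$.6]{BH}. Simplicity comes from Smith's construction \cite{Smi}, used in the same spirit as in \cite{BG,Gie}.

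\subsection*{Organization}

Section \ref{sec-trees} contains area estimates in trees of groups. Section \ref{sec-rope} adapts the rope trick to t.d.l.c.\ groups, and Section \ref{sec-twist} describes the twist. In Sections \ref{sec-emb} and \ref{sec-presc} we prove the two theorems without the simplicity requirement, which is added in Section \ref{sec-simple}.

\section{Areas in trees of groups}\label{sec-trees}

\subsection{Conventions}

Generating sets are symmetric and contain the identity. Let $G$ be a t.d.l.c.\ group with a compact generating set $S$. A \emph{relation} is a word over $S$ representing the identity. Fix an integer $k$. The \emph{area} of a relation is the least number of conjugates of relations of length at most $k$ whose product is that word in the free group on $S$. It is infinite if there is no such product. If two words $u,v$ represent the same element, the \emph{cost} of replacing $u$ by $v$ is the area of $uv^{-1}$.

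We let $\delta_G(n)$ be the supremum of the areas of relations of length at most $n$. The group $G$ is compactly presented if and only if $\delta_G$ is finite for some $k$. We always take $k$ large enough for the finitely many families of short relations that we use. Being a quasi-isometry invariant, the class of $\delta_G$ is unchanged when $G$ is divided by a compact normal subgroup. See \cite{CH} for background.

A compactly generated closed subgroup is \emph{undistorted} if its inclusion is a quasi-isometric embedding. We write $x\lesssim y$ if $x\leq Cy$ for a constant $C$ that may depend on the groups and generating sets, but not on the words or integers under consideration.

\subsection{Trees of groups}

Consider a finite tree of groups in which all vertex groups $G_v$ and edge groups $G_e$ are compactly generated t.d.l.c.\ groups, and all edge maps are open embeddings. Its fundamental group $G$ is an iterated amalgam. It is a t.d.l.c.\ group in which each $G_v$ is open \cite[Proposition 8.B.9]{CH}.

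Choose compact generating sets $S_v$ and $S_e$ such that $S_e\subset S_v$ whenever $v$ is an endpoint of $e$, and $S_e=G_e$ whenever $G_e$ is compact. Put $S=\bigcup S_v$. The Bass--Serre tree $T$ has the cosets $gG_v$ as vertices and the cosets $gG_e$ as edges.

\begin{lem}\label{tree}
Assume that every edge group is undistorted in $G$.
\begin{enumerate}[(i)]
\item Every vertex group is undistorted in $G$.
\item Let $\beta$ be a non-decreasing function such that every relation of length at most $n$ over a single $S_v$ has area at most $\beta(n)$ in $G$. Then $\delta_G\preccurlyeq n\beta(n)$.
\item If in addition the edge groups are compact and $\beta$ is superadditive, then $\delta_G\preccurlyeq\beta$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $w=s_1\cdots s_n$ represent an element of $G_v$, and choose vertices $v_j$ with $s_j\in S_{v_j}$. By inserting letters equal to $1$, we may assume that $v_1=v_n=v$ and that consecutive $v_j$ are equal or adjacent. This multiplies the length by a bounded factor and has linear cost. The cosets $s_1\cdots s_jG_{v_j}$ then form a closed path in $T$. When $v_j$ and $v_{j+1}$ are joined by $e$, this path crosses the edge $s_1\cdots s_jG_e$.

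Call a subword $u=s_{i+1}\cdots s_j$ an \emph{excursion} if the path crosses an edge of $T$ away from its base point just before $s_{i+1}$, and first crosses it back just after $s_j$. There are at most $n$ excursions, and any two are nested or disjoint. For an excursion we have $s_1\cdots s_iG_e=s_1\cdots s_jG_e$ for some $e$, so $u$ represents an element of $G_e$. Let $\bar u$ be a shortest word over $S_e$ for this element. By assumption $|\bar u|\leq C|u|$, for a constant $C\geq1$.

Let $u$ be an excursion or the whole word $w$. Replace each maximal excursion $u'$ properly contained in $u$ by $\bar u'$. The result $u^*$ is a word over a single vertex generating set, and $|u^*|\leq C|u|$. For $u=w$ this proves (i).

Now let $w$ be a relation. Working from the innermost excursions outwards, we see that the area of $w$ is at most the area of $w^*$ plus the sum of the areas of the words $u^*\bar u^{-1}$. These are at most $n+1$ relations, each of length at most $2Cn$, which gives (ii). If the edge groups are compact then $|\bar u|\leq 1$, so the lengths of these relations add up to at most $3n$. This gives (iii).
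\end{proof}

\begin{lem}\label{retract}
If the edge groups are compact and $G$ is compactly presented, then $\delta_{G_v}\preccurlyeq\delta_G$ for every vertex $v$.
\end{lem}

\begin{proof}
Let $o$ be the vertex $G_v$ of $T$. Define $\rho\colon G\to G_v$ to be the identity on $G_v$. For $g\notin G_v$, the first edge of the geodesic from $o$ to $go$ has the form $hG_e$ with $h\in G_v$, and we put $\rho(g)=h$ for one such $h$.

Let $s\in S_u$. The vertices $go$ and $gso$ are joined by a path through $gG_u=gsG_u$ which meets the orbit of $o$ only at its ends. If neither $g$ nor $gs$ is in $G_v$, the path avoids $o$, so $\rho(g)$ and $\rho(gs)$ represent the same edge. If only $g$ is in $G_v$, then $\rho(gs)\in gG_e$ for an edge $e$ at $v$. The case where only $gs$ is in $G_v$ is symmetric. If both are in $G_v$, then $s\in S\cap G_v$.

In all cases $\rho(g)^{-1}\rho(gs)$ lies in a fixed compact subset of $G_v$, so $\rho$ is a Lipschitz retraction. Applying $\rho$ to a filling in $G$ of a loop of $G_v$ gives a filling in $G_v$ with the same number of cells, all of bounded perimeter.
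\end{proof}

\section{The rope trick}\label{sec-rope}

Higman's rope trick (see \cite[IV.7]{LS}) transfers relations from a subgroup of a finitely presented group to a homomorphic image of that subgroup. It works for t.d.l.c.\ groups as long as the target is discrete. In this section $P$ is a compactly presented t.d.l.c.\ group and $D$ is a finitely generated discrete group.

\begin{defi}
A \emph{source} is a pair $(L,\varphi)$, where $L$ is an open, compactly generated, undistorted subgroup of $P$ and $\varphi\colon L\to D$ is a continuous homomorphism.
\end{defi}

Since $D$ is discrete, the graph $\{(l,\varphi(l)):l\in L\}$ of a source is an open subgroup of $P\times D$, isomorphic to $L$.

\begin{defi}
The \emph{rope group} of the sources $(L_1,\varphi_1),\dots,(L_r,\varphi_r)$ is the fundamental group of the following star of groups. The central vertex group is $P\times D$, and the leaves are copies $P_1,\dots,P_r$ of $P$. The $i$th edge identifies $(l,\varphi_i(l))$ with the copy of $l$ in $P_i$, for all $l\in L_i$.
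\end{defi}

Fix compact generating sets $S_i$ of $L_i$, a compact generating set $S_P$ of $P$ containing them, and a finite generating set $Y$ of $D$ containing the sets $\varphi_i(S_i)$. We generate each leaf by its copy of $S_P$. We generate the central group by $S_P$, $Y$ and the elements $(s,\varphi_i(s))$ with $s\in S_i$.

\begin{prop}\label{rope}
Let $G$ be the rope group, and assume that $\delta_P\preccurlyeq n^a$ with $a\geq2$.
\begin{enumerate}[(i)]
\item The subgroup $P\times D$ is open and undistorted in $G$.
\item If $s_1\cdots s_n$ is a relation over $S_i$, then the word $\varphi_i(s_1)\cdots\varphi_i(s_n)$ has area $\lesssim n^a$ in $G$.
\item Suppose that all relations of length $n$ over $Y$ have area $\lesssim n^{a'}$ in $G$, where $a'\geq a$. Then $G$ is compactly presented and $\delta_G\preccurlyeq n^{a'+1}$.
\end{enumerate}
\end{prop}

\begin{proof}
There is a continuous homomorphism $G\to P$ which kills $D$ and is the identity on every copy of $P$. It maps the $i$th edge group isomorphically onto $L_i$, which is undistorted in $P$. So the edge groups are undistorted in $G$, and (i) follows from Lemma \ref{tree}.

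For (ii), the copy of $s_1\cdots s_n$ in $P_i$ has area $\lesssim n^a$. At cost $n$, replace each of its letters by the two-letter word $s_j\varphi_i(s_j)$ of the central group. At cost $n^2$, commute letters to obtain
\[ (s_1\cdots s_n)\,\bigl(\varphi_i(s_1)\cdots\varphi_i(s_n)\bigr). \]
The first factor is a relation of $P$, so it can be removed at cost $\lesssim n^a$.

For (iii), a relation of length $n$ in the central group can be turned, at cost $\lesssim n^2$, into a relation over $S_P$ followed by a relation over $Y$. Both have length at most $n$. So relations of length $n$ in any vertex group have area $\lesssim n^{a'}$, and Lemma \ref{tree} applies.
\end{proof}

Note that $D$ is not assumed to be finitely presented. The point of (ii) is to produce its relations.

\section{Twisted compact extensions}\label{sec-twist}

The next construction is an instance of the Kaloujnine--Krasner embedding. It corresponds to the twisted double covers of \cite{ST}.

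\begin{prop}\label{twist}
Let $H$ be a subgroup of a discrete group $P_0$, and let $\tH\to H$ be a central extension whose kernel $\langle z\rangle$ has order two. Then there are
\begin{enumerate}[(i)]
\item a t.d.l.c.\ group $P$ and a surjective homomorphism $\pi\colon P\to P_0$ with compact open kernel $K$;
\item a continuous surjective homomorphism $\varphi\colon\pi^{-1}(H)\to\tH$ whose kernel is compact.
\end{enumerate}
\end{prop}

\begin{proof}
Let $R$ be a set of representatives of the left cosets of $H$, with $1\in R$. Put $\Omega=R\times\tH$, with the right action of $\tH$ on the second factor. Multiplication identifies $\Omega/\langle z\rangle=R\times H$ with $P_0$. Let $P$ be the group of permutations of $\Omega$ which commute with $\tH$ and induce a left translation of $P_0$. Let $\pi$ record this translation, and give $P$ the topology of pointwise convergence.

Let $g\in P_0$. For each $r\in R$ write $gr=r'h_r$ with $r'\in R$ and $h_r\in H$, and choose any lift $\tilde h_r\in\tH$. Then $(r,x)\mapsto(r',\tilde h_rx)$ is an element of $\pi^{-1}(g)$, and every element of $\pi^{-1}(g)$ arises in this way. Hence $\pi$ is onto and $K\cong\langle z\rangle^R$ is compact. It is open because it contains the stabilizer of any point of $\Omega$.

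An element of $\pi^{-1}(H)$ preserves $\{1\}\times\tH$ and acts on it as left multiplication by some element of $\tH$. This defines $\varphi$. It is onto because the lift $\tilde h_1$ is arbitrary. Its kernel is a point stabilizer, so it is compact and open.
\end{proof}

We apply this to a group with many central extensions, in the manner of P.~Hall \cite{Hall}. From now on
\[ F=\Z/2*\Z/2*\Z/2, \qquad H=(\Z/2\times\Z/2)\wr F. \]
We write $h_1,h_2,h_3$ for the generating involutions of $F$ when it is viewed inside $H$ or its extensions.

\begin{lem}\label{oracle}
For every function $\varepsilon\colon F\to\Z/2$ there is a central extension $\tH$ of $H$ by a group $\langle z\rangle$ of order two with the following property. It is generated by involutions $z,b,b',h_1,h_2,h_3$, the $h_i$ generate a copy of $F$, and
\[ \bigl(b\,g\,b'g^{-1}\bigr)^2=z^{\varepsilon(g)}\qquad\text{for all }g\in F. \]
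\end{lem}

\begin{proof}
Let $W$ be the $\Z/2$-vector space with basis $(e_g)_{g\in F}$. Define a bilinear form on $W$ by $\omega(e_{g'},e_g)=\varepsilon(g^{-1}g')$. It is invariant under left translations. Make $W\times W\times\Z/2$ into a group by setting
\[ (u,v,s)(u',v',s')=\bigl(u+u',\,v+v',\,s+s'+\omega(v,u')\bigr). \]
Let $\tH$ be its semidirect product with $F$, acting by translations. Put $z=(0,0,1)$, $b=(e_1,0,0)$ and $b'=(0,e_1,0)$. Then $z$ is central and $\tH/\langle z\rangle=H$. Finally $bgb'g^{-1}=(e_1,e_g,0)$, whose square is $(0,0,\varepsilon(g))$.
\end{proof}

\section{Embeddings with polynomial Dehn function}\label{sec-emb}

The goal of this section is the following form of Theorem \ref{thma}.

\begin{prop}\label{emb}
There is an integer $d\geq 2$ with the following property. For every finitely generated group $\Gamma$ there is a non-compact, compactly presented t.d.l.c.\ group $G$ such that:
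\begin{enumerate}[(i)]
\item $\delta_G\preccurlyeq n^d$;
\item $G$ has an open undistorted subgroup $K\times\Gamma$ with $K$ compact;
\item $G$ is generated by its compact subgroups.
\end{enumerate}
\end{prop}

We use two known results about discrete groups.

\begin{thm}[{\cite[Theorem 1.1]{BORS}}]\label{bors}
A finitely generated group whose word problem is in NP is an undistorted subgroup of a finitely presented group with polynomially bounded Dehn function.
\end{thm}

\begin{thm}[\cite{AMO,Osi}]\label{amo}
Every finitely generated group $Q$ is an undistorted subgroup of a quotient $\widehat Q$ of $F$. If $Q$ is finitely presented with polynomially bounded Dehn function, then $\widehat Q$ can be chosen with the same property.
\end{thm}

Indeed, \cite[Theorem 1.1]{AMO} gives a quotient of $F$ containing $Q$ which is hyperbolic relative to $Q$ and finitely many finite subgroups. In a finitely generated relatively hyperbolic group, the peripheral subgroups are undistorted. If they are finitely presented, then so is the group, and its Dehn function is bounded by the superadditive closure of theirs \cite{Osi}.

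\subsection{A finitely presented group independent of $\Gamma$}

Let $\Phi$ be the free group on the nine letters $b,b',h_1,h_2,h_3,x_1,x_2,x_3,q$. For a non-empty positive word $w$ in $x_1,x_2,x_3$, let $w(h)$ be the same word in $h_1,h_2,h_3$, and put
\[ c_w=\bigl(b\,w(h)\,b'\,w(h)^{-1}\bigr)^2,\qquad R_w=c_w\,w\,c_w^{-1}w^{-1},\qquad u_w=w\,q\,R_w\,q\,w^{-1}. \]
These are reduced words of length $\lesssim|w|$, and $R_w$ determines $w$. Let $A\leq\Phi$ be the subgroup generated by all the $u_w$. Let $\Lambda=\Phi*_A\Phi'$ be the double of $\Phi$ along $A$, where a prime denotes the second copy.

\begin{lem}\label{wp}
The word problem of $\Lambda$ is solvable in polynomial time.
\end{lem}

\begin{proof}
Consider a product $u_{w_1}^{\pm1}\cdots u_{w_m}^{\pm1}$ in which no factor is followed by its inverse. Its $j$th factor contains the block $(qR_{w_j}q)^{\pm1}$, and consecutive blocks are separated by $w_j^{-1}w_{j+1}$. This word is non-trivial unless $w_j=w_{j+1}$, in which case the two blocks have the same sign. So no letter $q^{\pm1}$ cancels, and all blocks survive in the reduced form of the product.

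To test whether a reduced word lies in $A$, group its letters $q^{\pm1}$ in consecutive pairs and read off the candidate factors from the blocks. Then compare their product with the given word. This takes polynomial time.

A word in $\Lambda$ is a sequence of syllables, alternately in $\Phi$ and $\Phi'$. If there are at least two syllables and none lies in $A$, the word is non-trivial. If a syllable lies in $A$, we may rewrite it letter by letter in the other copy. This lowers the number of syllables and does not increase the length. Repeating this decides the word problem in polynomial time.
\end{proof}

The word problem of the wreath product $H$ is also solvable in polynomial time. By Theorems \ref{bors} and \ref{amo} we may therefore fix, once and for all, a finitely presented group $P_0$ and an integer $a\geq2$ such that:
\begin{itemize}
\item $P_0$ contains $H\times\Lambda$, and hence $H$ and $\Lambda$, as undistorted subgroups;
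\item $\delta_{P_0}\preccurlyeq n^a$;
\item $P_0$ is generated by involutions.
\end{itemize}
We will prove Proposition \ref{emb} with $d=a+4$.

\subsection{Making $z$ commute with the relations of $\Gamma$}

By Theorem \ref{amo} we may assume that $\Gamma=F/N$ for a normal subgroup $N$. Let $\varepsilon$ be the indicator function of $N$, and let $\tH$ be given by Lemma \ref{oracle}. Apply Proposition \ref{twist} to $H\leq P_0$ and $\tH$. We obtain $\pi\colon P\to P_0$, with kernel $K$, and $\varphi_1\colon\pi^{-1}(H)\to\tH$. Since $K$ is compact, $P$ is compactly presented with $\delta_P\preccurlyeq n^a$. It is generated by $K$ and the preimages of subgroups of order two, all of which are compact.

Take a second copy of $F$, with generators $x_1,x_2,x_3$, and define the discrete groups
\[ B=F*_N\bigl(N\times\langle z\rangle\bigr),\qquad E=\tH*_{\langle z\rangle}B. \]
The groups $\tH$ and $B$ are generated by
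\[ Y_1=\{1,z,b,b',h_1,h_2,h_3\}\qquad\text{and}\qquad Y_2=\{1,z,x_1,x_2,x_3\} \]
respectively. So $E$ is generated by $Y=Y_1\cup Y_2$, whose non-trivial elements are involutions. We identify the inverse of a letter of $Y$ with that letter, which only ever has linear cost.

By Lemma \ref{oracle}, in $E$ we have
\begin{equation}\label{query}
c_w=z\ \text{ if } w\in N,\qquad c_w=1\ \text{ if } w\notin N.
\end{equation}
As $z$ commutes with $N$, it follows that $R_w=1$ in $E$ for \emph{every} $w$. Consider the homomorphism $\Phi\to E$ which kills $q$ and sends every other letter to the element of the same name. It kills $A$, so it extends to a homomorphism $\Lambda\to E$ which is trivial on $\Phi'$. Composing with $\pi$ gives $\varphi_2\colon\pi^{-1}(\Lambda)\to E$.

The subgroups $L_1=\pi^{-1}(H)$ and $L_2=\pi^{-1}(\Lambda)$ are open, compactly generated and undistorted in $P$. So $(L_1,\varphi_1)$ and $(L_2,\varphi_2)$ are sources with target $E$. We generate $L_1$ by $S_1=\varphi_1^{-1}(Y_1)$, and $L_2$ by the preimage $S_2$ of the natural generating set of $\Lambda$. Let $G_1$ be the rope group of these two sources.

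\begin{lem}\label{first}
The group $G_1$ is compactly presented, and $\delta_{G_1}\preccurlyeq n^{a+3}$.
\end{lem}

\begin{proof}
We bound the areas in $G_1$ of the relations of $E$ in four steps.

\emph{Relations of length $n$ over $Y_1$ have area $\lesssim n^a$.} Lift each letter to $S_1$. The product of the lifts lies in $\ker\varphi_1$, which is contained in $S_1$. Appending its inverse gives a relation over $S_1$ of length $n+1$, and Proposition \ref{rope}(ii) applies.

\emph{If a word $w$ in $x_1,x_2,x_3$ represents an element of $N$, then $zwzw^{-1}$ has area $\lesssim(|w|+1)^a$.} We may assume that $w$ is non-empty. The word $u_w(u_w')^{-1}$ is a relation of $\Lambda$ of length $\lesssim|w|$. As before, it lifts to a relation over $S_2$ after appending one letter of $K$. The image of this relation under $\varphi_2$ is $wR_ww^{-1}$, up to trivial letters. So $R_w$ has area $\lesssim|w|^a$ by Proposition \ref{rope}(ii). By \eqref{query} and the first step, we can replace the two subwords $c_w^{\pm1}$ of $R_w$ by $z$ at cost $\lesssim|w|^a$.

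\emph{Relations of length $n$ over $Y_2$ have area $\lesssim n^{a+1}$.} By the normal form theorem in the amalgam $B$, a relation involving $z$ has a subword $zwz$, where $w$ is a possibly empty word without $z$ representing an element of $N$. Replacing $zwz$ by $w$ shortens the word and costs $\lesssim n^a$. After at most $n$ replacements we are left with a relation of $F$, which has linear area.

\emph{Relations of length $n$ over $Y$ have area $\lesssim n^{a+2}$.} Cut the relation into non-empty subwords, alternately over $Y_1$ and $Y_2$. If there are at least two, the normal form theorem in $E$ shows that one of them represents $1$ or $z$. Replace it by that letter, at cost $\lesssim n^{a+1}$. Since $1$ and $z$ lie in $Y_1\cap Y_2$, this lowers the number of subwords, and it does not increase the length. At most $n$ such steps reduce us to the previous cases.

The lemma now follows from Proposition \ref{rope}(iii).
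\end{proof}

\subsection{Killing the relations of $\Gamma$}

\begin{proof}[Proof of Proposition \ref{emb}]
Comparing presentations shows that $B\cong(F*_NF)\rtimes\langle z\rangle$, where $z$ exchanges the two copies of $F$. So $B_0=\langle F,zFz\rangle$ has index two in $B$ and is the double of $F$ along $N$. The quotient map $F\to\Gamma$ and the trivial map $zFz\to\Gamma$ agree on $N$. They therefore define a homomorphism $\theta\colon B_0\to\Gamma$.

The subgroup $B$ is undistorted in $E$ by Lemma \ref{tree}(i), and $P\times E$ is open and undistorted in $G_1$ by Proposition \ref{rope}(i). So $K\times B_0$ is an open, compactly generated, undistorted subgroup of $G_1$. Together with the homomorphism $(\kappa,l)\mapsto\theta(l)$, it is a source in $G_1$ with target $\Gamma$. Let $G$ be its rope group.

Let $w$ be a relation of $\Gamma$ of length $n$, read as a word in the $x_i$. Let $w^z$ be the same word in the generators $zx_iz$ of $B_0$. Then $w(w^z)^{-1}$ is a relation of $B_0$ of length $2n$. Its image under $\theta$ is $w$, up to trivial letters. By Lemma \ref{first} and Proposition \ref{rope}(ii), the word $w$ has area $\lesssim n^{a+3}$ in $G$. By Proposition \ref{rope}(iii), $G$ is compactly presented and $\delta_G\preccurlyeq n^{a+4}$.

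The subgroup $G_1\times\Gamma$ is open and undistorted in $G$, hence so is $K\times\Gamma$. The group $G$ is non-compact because it contains the infinite discrete subgroup $E$. Finally $G$ is generated by copies of $P$, $E$ and $\Gamma$, each of which is generated by compact subgroups.
\end{proof}

\begin{rmq}
The groups $P$ obtained for different $\Gamma$ are all quasi-isometric to $P_0$, and $z$ is invisible in their large-scale geometry. It becomes visible in $E$, where $z$ is no longer central.
\end{rmq}

\section{Prescribing the Dehn function}\label{sec-presc}

In this section we prove Theorem \ref{thmb} without simplicity.

\begin{prop}\label{presc}
Let $\Delta\colon\N\to\N$ be superadditive, with $\Delta(n)\geq n^{d+1}$, and let $\Gamma$ be a finitely generated group. There is a non-compact, compactly presented t.d.l.c.\ group $G'$ with $\delta_{G'}\approx n\Delta(n)$, which is generated by its compact subgroups and contains $\Gamma$ as a discrete undistorted subgroup.
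\end{prop}

\subsection{A distorted cyclic subgroup}

We use the following theorem of Olshanskii.

\begin{thm}[\cite{Ol1}]\label{length}
Let $\ell\colon Q\to\N$ be a symmetric subadditive function on a group $Q$, vanishing only at the identity. Assume that the cardinality of $\{\ell\leq r\}$ grows at most exponentially with $r$. Then $Q$ embeds in a finitely generated group whose word length, restricted to $Q$, is bi-Lipschitz equivalent to $\ell$.
\end{thm}

Say that an integer $m$ \emph{has weight} $n\geq1$ if $|m|\leq n^{d+1}$ or $|m|=\Delta(n)$. Let $\ell(m)$ be the least total weight of an expression of $m$ as a sum of such integers. This function is symmetric and subadditive, and vanishes only at $0$. At most $2n^{d+1}+3$ integers have weight $n$, and $r$ is an ordered sum of positive integers in at most $2^r$ ways. So the growth condition of Theorem \ref{length} holds. Moreover
\begin{equation}\label{ell}
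\ell(m)\lesssim|m|^{1/(d+1)},\qquad \ell(\Delta(n))\leq n,\qquad |m|\leq\Delta(\ell(m)).
\end{equation}
The last inequality holds because $\Delta$ is superadditive and integers of weight $n$ have absolute value at most $\Delta(n)$.

By Theorem \ref{length} there is a finitely generated group $\Gamma_0$ with an element $t$ of infinite order such that $|t^m|$ is bi-Lipschitz equivalent to $\ell(m)$. Let $G$ and $K$ be given by Proposition \ref{emb} applied to $\Gamma\times\Gamma_0$. Choose a compact generating set $S$ of $G$ containing $K$ and $t$. For $m\neq0$, let $v_m$ be a shortest word over $S$ representing $t^m$, with $v_{\pm1}=t^{\pm1}$ and $v_{-m}=v_m^{-1}$. Its length is bi-Lipschitz equivalent to $\ell(m)$.

\begin{lem}\label{unfold}
In $G$, the cost of replacing $v_m$ by the word $t^m$ is $\lesssim|m|$.
\end{lem}

\begin{proof}
We may assume $m\geq2$. By \eqref{ell} and the bound $\delta_G\preccurlyeq n^d$, replacing $v_m$ by $v_{\lfloor m/2\rfloor}v_{\lceil m/2\rceil}$ costs $\lesssim m^{d/(d+1)}$. Repeat this until all indices equal $1$. At stage $j$ there are at most $2^j$ factors, with indices at most $\lceil m/2^j\rceil$. The total cost is
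\[ \lesssim\sum_{2^j<m}2^j\,(m/2^j)^{d/(d+1)}\lesssim m. \qedhere \]
\end{proof}

\subsection{The amalgam}

\begin{proof}[Proof of Proposition \ref{presc}]
Let $J=K\times\langle t\rangle$, an open subgroup of $G$. Let $D_\infty=\langle\sigma,\tau\mid\sigma^2,\tau^2\rangle$, and put
\[ G'=G*_J\,(J\times D_\infty). \]
This group is non-compact and generated by its compact subgroups. It retracts onto its open subgroup $G$, so $\Gamma$ is discrete and undistorted in $G'$.

We measure areas using the generators $S\cup\{\sigma,\tau\}$ and the following relators: the short relations of $G$, the words $\sigma^2$ and $\tau^2$, and the commutators $[\sigma,s]$ and $[\tau,s]$ for $s\in K\cup\{t\}$. The upper bound below shows that relations of any fixed length have bounded area for these relators. So they compute $\delta_{G'}$ up to $\approx$.

\emph{Upper bound.} Let $u$ be a word over $S$, of length at most $n$, representing an element $\kappa t^m$ of $J$. Then $\ell(m)\leq Cn$ for some constant $C$, so $|m|\leq\Delta(Cn)$ by \eqref{ell}. Replacing $u$ by $\kappa v_m$ costs $\lesssim n^d$. By Lemma \ref{unfold}, replacing $u$ by the word $\kappa t^m$ therefore costs $\lesssim\Delta(Cn)$. The letters $\sigma$ and $\tau$ commute with this word at cost $|m|+1$. Hence replacing $\sigma u\sigma$ or $\tau u\tau$ by $u$ costs $\lesssim\Delta(Cn)$.

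The group $G'$ is the amalgam of $G$, $J\times\langle\sigma\rangle$ and $J\times\langle\tau\rangle$ along $J$. By the normal form theorem, a relation involving $\sigma$ or $\tau$ has a subword $\sigma u\sigma$ or $\tau u\tau$, with $u$ a possibly empty word over $S$ representing an element of $J$. So at most $n$ of the above replacements reduce a relation of length $n$ to a relation of $G$ of length at most $n$. Its area is thus $\lesssim n\Delta(Cn)+n^d$, and $\delta_{G'}\preccurlyeq n\Delta(n)$.

\emph{Lower bound.} Identify the Cayley graph of $D_\infty$ with the line $\Z$, so that $(\sigma\tau)^n$ corresponds to $2n$. Composing with the homomorphism $G'\to D_\infty$ which kills $G$ gives a function $\eta\colon G'\to\Z$. It is constant along edges labelled by $S$, and changes by $\pm1$ along edges labelled by $\sigma$ or $\tau$.

Choose representatives of the left cosets of $J\times D_\infty$, including $1$. Every $g\in G'$ is uniquely of the form $r\kappa t^m\gamma$, with $r$ a representative, $\kappa\in K$ and $\gamma\in D_\infty$. Put $\xi(g)=m$. Then $\xi$ is constant along edges labelled by $\sigma$, $\tau$ or $K$, and $\xi(gt)=\xi(g)+1$. For a path $g_0,\dots,g_p$ in the Cayley graph of $G'$, set
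\[ I=\sum_{j=0}^{p-1}\xi(g_j)\bigl(\eta(g_{j+1})-\eta(g_j)\bigr). \]
This quantity is additive under concatenation. It changes sign when the path is reversed, because $\xi$ is constant along the edges where $\eta$ changes. It vanishes on every loop labelled by a relation over $S$, by $\sigma^2$ or by $\tau^2$. On the loop based at $g$ and labelled $[\sigma,s]$ or $[\tau,s]$, its absolute value is $|\xi(gs)-\xi(g)|\leq1$. So the area of any loop is at least $|I|$.

Now take $m=\Delta(n)$ and the loop based at $1$ labelled by
\[ (\sigma\tau)^n\,v_m\,(\sigma\tau)^{-n}\,v_m^{-1}. \]
Its length is $\lesssim n$ by \eqref{ell}. We have $\xi=0$ along the first dihedral side and $\xi=m$ along the second, so $|I|=2n\Delta(n)$. Therefore $n\Delta(n)\preccurlyeq\delta_{G'}$.
\end{proof}

\section{Simple groups}\label{sec-simple}

\subsection{Smith's groups}

We recall the construction of \cite{Smi} in the case we need. Let $M\leq\Sym(X)$ be a closed permutation group, with $|X|>1$. Let $T$ be the bipartite tree whose vertices in one part $V$ have degree $|X|$, and whose vertices in the other part $V'$ have degree $3$.

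Colour the oriented edges of $T$ as follows. Those leaving a vertex of $V$ are coloured bijectively by $X$. Those leaving a vertex of $V'$ are coloured bijectively by a disjoint set of three colours. All edges entering a given vertex receive the same colour. Let $\mathcal U(M)$ be the group of automorphisms of $T$ which preserve $V$ and whose local action at every vertex of $V$, read through the colouring, belongs to $M$. This is the group $\mathcal U(M,\Sym(3))$ of \cite{Smi}. It carries the topology of pointwise convergence.

\begin{thm}[{\cite[Theorem 1 and Section 3]{Smi}}]\label{smith}
Assume that the point stabilizers of $M$ are compact and generate $M$. Then $\mathcal U(M)$ is a closed subgroup of $\mathrm{Aut}(T)$, and it is a non-discrete simple t.d.l.c.\ group. It is transitive on $V$, and its orbits on $V'$ correspond bijectively to the orbits of $M$ on $X$. The stabilizer of a vertex of $V$ induces $M$ on its neighbours.
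\end{thm}

\begin{prop}\label{simple}
Let $G$ be a non-compact, compactly presented t.d.l.c.\ group generated by its compact subgroups. Let $\Gamma\leq G$ be a finitely generated discrete undistorted subgroup, and let $\beta$ be a superadditive function with $\delta_G\preccurlyeq\beta$. Then $\Gamma$ is a discrete undistorted subgroup of a non-discrete, compactly presented, simple t.d.l.c.\ group $G^*$ such that
\[ \delta_G\preccurlyeq\delta_{G^*}\preccurlyeq\beta. \]
\end{prop}

\begin{proof}
Every compact subgroup of $G$ lies in a compact open subgroup. Since $G$ is compactly generated, it is generated by finitely many compact open subgroups $U_1,\dots,U_r$. Adding one to the list, we may assume that $U_1\cap\Gamma=1$. Let $X=\bigsqcup_iG/U_i$, and let $M$ be the image of $G$ in $\Sym(X)$. It is closed, and is the quotient of $G$ by a compact normal subgroup contained in $U_1$. So $\delta_M\approx\delta_G$, and $\Gamma$ is a discrete undistorted subgroup of $M$. The point stabilizers of $M$ are compact and generate $M$. Put $G^*=\mathcal U(M)$.

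By Theorem \ref{smith}, the quotient graph $G^*\backslash T$ has one vertex from $V$, $r$ vertices from $V'$, and $r$ edges. So $G^*$ is the fundamental group of a star of groups, whose central group is the stabilizer $G^*_v$ of a vertex $v\in V$.

The point stabilizers of $M$ have finite orbits on $X$. By induction on the distance, the stabilizer in $G^*$ of an edge has finite orbits on $T$. It is therefore compact, as well as open. It follows that the leaf groups are compact, and that the local action $G^*_v\to M$ is a quotient map with compact kernel. Thus $\delta_{G^*_v}\approx\delta_G$.

For a suitable constant $C$, relations of length $n$ in the vertex groups have area at most $C\beta(Cn)+Cn$, which is a superadditive function of $n$. By Lemma \ref{tree}(iii), $G^*$ is compactly presented and $\delta_{G^*}\preccurlyeq\beta$. By Lemma \ref{retract}, $\delta_G\preccurlyeq\delta_{G^*}$.

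It remains to embed $\Gamma$. For $\mu\in M$ there is a unique automorphism $g_\mu$ of $T$ which fixes $v$, changes the colours in $X$ according to $\mu$, and preserves the three other colours. It is constructed sphere by sphere around $v$. By uniqueness, $\mu\mapsto g_\mu$ is a homomorphism, and it splits $G^*_v\to M$. The resulting copy of $\Gamma$ is discrete and undistorted in $G^*_v$, because its image in $M$ is. Finally $G^*_v$ is open in $G^*$, and undistorted by Lemma \ref{tree}(i).
\end{proof}

\subsection{Proofs of the main results}

\begin{proof}[Proof of Theorem \ref{thma}]
Apply Proposition \ref{simple}, with $\beta(n)=n^d$, to the group given by Proposition \ref{emb}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmb}]
Put $\Delta(n)=\lfloor f(n)/n\rfloor$ for $n\geq 1$, and $\Delta(0)=0$. This function is superadditive and satisfies $\Delta(n)\geq n^{d+1}$. The function $\beta(n)=n\Delta(n)$ is superadditive too, and $\beta\approx f$. Apply Proposition \ref{simple} to the group given by Proposition \ref{presc}.
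\end{proof}

\begin{proof}[Proof of Corollary \ref{corc}]
Apply Theorem \ref{thmb} to $f(n)=n^\alpha$. Distinct exponents give inequivalent Dehn functions, hence non-quasi-isometric groups. A finitely generated group quasi-isometric to a compactly presented group is finitely presented and has an equivalent Dehn function. Since there are only countably many finitely presented groups, this can happen for only countably many $\alpha$.
\end{proof}

\begin{rmq}
Le Boudec \cite{LB} proved that the Schlichting completion of a finitely presented group along a finitely generated commensurated subgroup is compactly presented. There are only countably many such completions. By Corollary \ref{corc}, they do not account for all compactly presented simple t.d.l.c.\ groups, even up to quasi-isometry.
\end{rmq}

\end{document}
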